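\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\ms}{{\rm ms}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Stability estimates for the metric in inverse transport theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a refractive medium, particles follow the geodesics of a Riemannian metric between collisions. We show that the time-dependent albedo operator determines an arbitrary compact Riemannian manifold with boundary, in any dimension $n\ge2$. When errors are measured in a $1$-Wasserstein distance, the determination is H\"older stable with every exponent less than one. Conjugate points, trapped geodesics and non-convex boundaries are allowed. The absorption and scattering coefficients are unknown bounded functions, the latter with a positive lower bound, and the observation time is optimal.

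When the phase function is known, smooth absorption and scattering coefficients that depend only on position are recovered with the same stability. For such media the measurements are Lipschitz functions of the parameters, and the exponent one cannot be reached in the inverse estimates.
\end{abstract}

{\bf keywords:} Linear transport; inverse problems; broken geodesics; stability estimates; Wasserstein distance.

\section{Introduction}

We study the recovery of the geometry in the time-dependent linear transport equation
\begin{equation}\label{eq:rte}
\partial_tu+Xu+\sigma(x,v)u=\int_{S_xM}k(x,v',v)\,u(t,x,v')\,dv',\qquad (x,v)\in SM.
\end{equation}
Here $(M,g)$ is a smooth compact connected Riemannian manifold of dimension $n\ge2$ with non-empty boundary $\Sigma$, $SM$ is its unit sphere bundle, and $X$ generates the geodesic flow. The metric describes the index of refraction, while $\sigma$ and $k$ are the absorption and scattering coefficients. The medium is empty at $t=0$. The albedo operator sends the values of $u$ on incoming directions at $\Sigma$ to its values on outgoing directions.

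Most of inverse transport theory assumes that $g$ is known. When it is not, the particles that do not scatter provide the lens data, which do not determine a general manifold \cite{CK}. The particles that scatter once carry more information, namely the endpoints, end directions and lengths of once-broken geodesics. Kurylev, Lassas and Uhlmann \cite[Theorem 1.1]{KLU} proved that this \emph{broken scattering relation} determines every compact manifold with boundary of dimension $n\ge3$. They extracted the relation from transport measurements when $M$ is a strictly convex subset of a simple manifold, the coefficients are smooth and $k$ is positive \cite[Theorem 1.2]{KLU}. This leaves two questions. Do transport measurements determine a general manifold? If they do, how stable is the determination? Our objective is to answer both.

The second question requires a suitable notion of error. Take the unit ball with the metric $c^2dx^2$, where $c$ is constant. A particle that enters with tangential momentum $\xi$ and does not scatter leaves after the time $2(c^2-|\xi|^2)^{1/2}$. The ballistic signals for two values of $c$ therefore have disjoint supports, and the albedo operators remain far apart in the $L^1$ operator norm however close these values are. A change of metric displaces the signal, and the distance between measurements should charge a displacement in proportion to its size. We use a $1$-Wasserstein distance, which has this property. We prove that an error $\delta$ in this distance produces an error $O(\delta^{1-\eps})$ on the metric, for every $\eps>0$, with no assumption on the geodesic flow.

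Two difficulties are specific to general manifolds. First, conjugate points refocus particles that have already scattered, so that the kernels of multiple scattering may be as singular as that of single scattering at some points. We show that their mass in a set is nevertheless bounded by a power of the volume of the set. Second, only the sum of the lengths of the two legs of a broken geodesic is measured. We separate the legs by differentiating the data and using the first variation formula. This argument is stable, and it works in dimension two.

\medskip

Section \ref{sec:main} describes the measurements and states the results. Section \ref{sec:fwd} contains the forward theory, and section \ref{sec:ms} the estimates on multiple scattering. The theorems are proved in section \ref{sec:inv}. The proofs of the estimates on the collision expansion are postponed to section \ref{sec:app}.

The decomposition of the albedo operator by the number of collisions is classical; see \cite{CS,BJ10} and the review \cite{Bal}. Bal and Jollivet \cite{BJ17} introduced Wasserstein errors in inverse transport, for the stationary Euclidean problem. We use their technique of estimating multiple scattering against Lipschitz test functions supported in thin tubes. The use of minimizing segments to exclude spurious intersections of geodesics is taken from \cite{KLU}.

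For the recovery of $(\sigma,k)$ when the metric is known, see \cite{McD,MST,Rez}; simple manifolds with a magnetic field are treated in \cite{AY}. Uniqueness from the broken scattering relation was extended to simple surfaces in \cite{ILS} and to foliated Finsler manifolds in \cite{dHILS}, and a part of the relation is used in non-trapping elastic media in \cite{UZ}. These three papers give no stability estimate for the relation, and we know of none for the metric in \eqref{eq:rte} on general manifolds. For comparison, the wave equation gives H\"older stability near generic simple metrics \cite{SU}, while the estimate of \cite{BILL} for general manifolds, from boundary spectral data, is doubly logarithmic. That the natural operator norm is too strong to compare different metrics was observed for waves in \cite{SUV}.

\section{Measurement setting and main results}\label{sec:main}

We fix an observation time $T>0$ and a constant $A\ge1$. The coefficients $(\sigma,k)$ are \emph{admissible} when they are Borel functions with
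\begin{equation}\label{eq:adm}
0\le\sigma\le A,\qquad A^{-1}\le k\le A.
\end{equation}
Since $T$ is finite, no subcriticality condition is needed.

Let $\Gamma_g=\{\xi\in T^*\Sigma:\ |\xi|_g<1\}$, with its symplectic volume $d\xi$. For $\xi\in\overline{\Gamma_g}$, there is a unique unit vector $v$ at the base point of $\xi$ that does not point outward and satisfies $g(v,\cdot)|_{T\Sigma}=\xi$. Incoming directions are labeled by $\xi\in\Gamma_g$ in this way. An outgoing direction $v$ is given the label $\eta\in\Gamma_g$ of $-v$.

A \emph{path with $m$ collisions} starts from $\xi\in\Gamma_g$ at time $0$. At times $0<t_1<\dots<t_m$ it is at interior points $x_i$, where its direction changes from $v_i^-$ to $v_i$. Otherwise it follows unit speed geodesics, until the first time $L>t_m$ at which it returns to $\Sigma$. We keep the paths with $L<T$. Those that leave tangentially form a null set (Lemma \ref{lem:flux}), and the others have an exit label $\eta$. Let $\mu_m$ be the image of the measure
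\begin{equation}\label{eq:paths}
e^{-\int_0^L\sigma}\ \prod_{i=1}^mk(x_i,v_i^-,v_i)\ d\xi\,dt_1dv_1\cdots dt_mdv_m
\end{equation}
under the map that assigns to a path the point
\[
z=(\xi,\eta,L)\in Z:=T^*\Sigma\times T^*\Sigma\times\R .
\]
The \emph{albedo measure} is
\[
\mu=\mu_0+\mu_1+\mu_\ms,\qquad \mu_\ms=\sum_{m\ge2}\mu_m .
\]
The three terms are the ballistic, single scattering and multiple scattering contributions. By the Duhamel expansion of \eqref{eq:rte}, $\mu$ is the kernel of the albedo operator for delays less than $T$: the response to a source $u_-$, tested against $\varphi$, is $\iint u_-(t,\xi)\varphi(t+L,\eta)\,dt\,d\mu$.

We fix a complete Riemannian metric on $Z$ and set
\[
W(\mu,\mu')=\sup\big\{\la\phi,\mu-\mu'\ra:\ \|\phi\|_\infty\le1,\ {\rm Lip}(\phi)\le1,\ \phi=0\text{ for }L\ge T\big\}.
\]
Blurring or displacing sources, detectors and clocks by at most $h$ changes $\mu$ by $O(h)$ in this distance. The distance is an average over sources, so it is weaker than a supremum over sources of the corresponding errors.

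Let $M_1$ and $M_2$ be compact connected manifolds of dimension $n\ge2$ with the same boundary $\Sigma$. They are not assumed diffeomorphic. Our a priori information is that $g_j\in\cB_j$, where $\cB_j$ is a set of metrics on $M_j$ that is compact in the $C^\infty$ topology. The metrics need not agree on $\Sigma$. We write $\rad(M,g)=\max_x\dist(x,\Sigma)$, denote by $\mu^j$ the albedo measure of $(M_j,g_j,\sigma_j,k_j)$, and put $\delta=W(\mu^1,\mu^2)$.

\begin{theorem}\label{thm:metric}
Assume that $T>2\rad(M_1,g)$ for all $g\in\cB_1$. There are constants $\delta_0>0$ and $C_{l,\eps}$ with the following property. If $g_j\in\cB_j$, the coefficients $(\sigma_j,k_j)$ are admissible, and $\delta\le\delta_0$, then there is a diffeomorphism $\Psi:M_1\to M_2$, equal to the identity on $\Sigma$, such that
\begin{equation}\label{eq:stab}
\|\Psi^*g_2-g_1\|_{C^l(M_1)}\le C_{l,\eps}\,\delta^{1-\eps}\qquad\text{for all }l\ge0,\ 0<\eps<1 .
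\end{equation}
The constants depend only on $\cB_1,\cB_2,A,T$, and on the fixed norms and distance.
\end{theorem}

In particular $\mu^1=\mu^2$ implies that the manifolds are isometric. The time cannot be shortened: if $T<2\rad(M,g)$, no recorded path visits the points at depth greater than $T/2$, and the metric can be changed there at will.

General coefficients $\sigma(x,v)$ and $k(x,v',v)$ are subject to a gauge invariance \cite{ST}. To recover the whole medium, we consider the usual model
\begin{equation}\label{eq:model}
\sigma=\sigma(x),\qquad k(x,v',v)=\kappa(x)\,\Theta(\la v',v\ra_g),
\end{equation}
where $\Theta$ is a known smooth positive function on $[-1,1]$.

\begin{theorem}\label{thm:coef}
In the setting of Theorem \ref{thm:metric}, assume that the coefficients have the form \eqref{eq:model}, with $\sigma_j$ and $\kappa_j$ in fixed bounded subsets of $C^\infty(M_j)$. Then, with the same $\Psi$ and with constants that also depend on these sets and on $\Theta$,
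\[
\|\sigma_2\circ\Psi-\sigma_1\|_{C^l}+\|\kappa_2\circ\Psi-\kappa_1\|_{C^l}\le C_{l,\eps}\,\delta^{1-\eps}
\]
for all $l\ge0$ and $0<\eps<1$.
\end{theorem}

No injectivity of the geodesic X-ray transform is required. The last result shows that $W$ is adapted to the problem and that the range of exponents is optimal.

\begin{theorem}\label{thm:sharp}
For media as in Theorem \ref{thm:coef} on the same manifold, and for any $T$,
\begin{equation}\label{eq:fwd}
\delta\le C\big(\|g_1-g_2\|_{C^1}+\|\sigma_1-\sigma_2\|_\infty+\|\kappa_1-\kappa_2\|_\infty\big).
\end{equation}
For $l\ge2$, estimate \eqref{eq:stab} is false with $\eps=0$, even near the Euclidean ball.
\end{theorem}

Let us add two remarks. The constants in Theorems \ref{thm:metric} and \ref{thm:coef} come in part from a compactness argument, and we have no explicit bound for them. Also, the estimates apply to particle counts. Suppose that $g|_{T\Sigma}$ is known and $\sigma\ge\int k\,dv$, so that $\mu/|\Gamma_g|$ is the law of the detected particles under uniform illumination. Since $\dim Z=4n-3$, the normalized counts of $P$ independent particles are at expected distance $O(P^{-1/(4n-3)})$ from $\mu$ \cite{Dud}. Any medium in the class that fits the counts to this order thus approximates the true one, in probability, at the rate $P^{-(1-\eps)/(4n-3)}$.

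\section{Forward theory}\label{sec:fwd}

We embed $M$ in a closed manifold $N$ of the same dimension. Metrics near a given one are extended to $N$ by means of a linear extension operator that is bounded on every $C^l$ \cite{See}. The constants $C,c>0$ are uniform for $g$ in a compact set of metrics and for admissible coefficients.

We shall often use the following interpolation inequality \cite[Chapter 5]{AF}. If $f$ ranges over a bounded subset of $C^\infty(\overline\Omega)$, where $\Omega$ is a bounded Lipschitz domain, then
\begin{equation}\label{eq:interp}
\|f\|_{C^l(\overline\Omega)}\le C_{l,\eps}\|f\|_{L^1(\Omega)}^{1-\eps},\qquad l\ge0,\ 0<\eps<1.
\end{equation}

\subsection{Geodesics issued from the boundary}

Let $\gamma_\xi$ be the geodesic of $N$ with incoming label $\xi$. Let $\tau(\xi)\in(0,\infty]$ be its first return time to $\Sigma$, which is lower semicontinuous in $(g,\xi)$ for $\xi\in\Gamma_g$. On $\Gamma_g\times\R$ we define
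\[
\pi_g(\xi,s)=\gamma_\xi(s),\qquad \Phi_g(\xi,s)=(\gamma_\xi(s),\dot\gamma_\xi(s)).
\]
The map $\Phi_g$ is a local diffeomorphism into $SN$, and it is injective on $\{0\le s<\tau(\xi)\}$. By Santal\'o's formula it carries $d\xi\,ds$ to the Liouville measure $dx\,dv$. In particular $\pi_g$ is a submersion.

For $Y=(\dot\xi,\dot s)\in T_\xi\Gamma_g\times\R$, the field $J_Y(s)=d\pi_g(\xi,s)Y$ is a Jacobi field along $\gamma_\xi$. The map $Y\mapsto(J_Y(s),J_Y'(s))$ is injective, since it is the differential of $\Phi_g$. The product $\la J_Y(s),\dot\gamma_\xi(s)\ra$ is constant in $s$. Evaluating it at $s=0$ gives the first variation formula
\begin{equation}\label{eq:first}
\la J_Y(s),\dot\gamma_\xi(s)\ra_g=\xi(\dot y)+\dot s,
\end{equation}
where $\dot y\in T\Sigma$ is the projection of $\dot\xi$. The right-hand side does not depend on $g$. We set
\[
K_g(\xi,s)=\{Y:\ J_Y(s)=0\}.
\]
This space has dimension $n-1$ and depends continuously on $(\xi,s)$.

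Let $\tau_{\rm cut}(\xi)$ be the cut time of $\gamma_\xi$ in $N$, a continuous function of $\xi$ (see \cite{Sak} for the facts on cut points used here). We call $(\xi,s)$ \emph{short} if
\[
0\le s<\min\big(\tau(\xi),\tau_{\rm cut}(\xi),T/2\big).
\]
This is an open condition in $\Gamma_g\times[0,\infty)$. Every subsegment of a short segment is the unique minimizing geodesic between its endpoints, and these are not conjugate. The next lemma is contained in \cite[Section 2.1]{KLU}.

\begin{lemma}\label{lem:short}
If $T>2\rad(M,g)$, every $x\in M$ equals $\pi_g(\xi,s)$ for some short $(\xi,s)$.
\end{lemma}

\begin{proof}
Let $\gamma_\xi|_{[0,s]}$ be a shortest geodesic from $\Sigma$ to $x$. It is normal to $\Sigma$, and $s<\min(\tau(\xi),T/2)$. For small $r>0$, the point $\gamma_\xi(-r)$ lies outside $M$, at distance $r$ from $\Sigma$. Every curve from this point to $x$ crosses $\Sigma$, so $\gamma_\xi$ minimizes on $[-r,s]$. Thus $\gamma_\xi(0)$ precedes the cut point of $x$ on the reversed geodesic. By the symmetry of cut points, $s<\tau_{\rm cut}(\xi)$.
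\end{proof}

\subsection{Broken geodesics and single scattering}

We define the set of \emph{pairs} and the data map by
\begin{gather*}
\cP_g=\{p=(\xi,s,\eta,t)\in(\Gamma_g\times\R)^2:\ \pi_g(\xi,s)=\pi_g(\eta,t)\},\\
F(p)=(\xi,\eta,s+t).
\end{gather*}
The set $\cP_g$ is a manifold of dimension $3n-2$. It has local coordinates $(x,v,w)$, where $(x,v)=\Phi_g(\xi,s)$ and $(x,w)=\Phi_g(\eta,t)$. We call $x$ the vertex. A pair is \emph{nondegenerate} if $v\ne-w$, and \emph{short} if $(\xi,s)$ and $(\eta,t)$ are short. It is \emph{interior} if $0<s<\tau(\xi)$, $0<t<\tau(\eta)$ and $s+t<T$. Interior pairs form an open set $\cP_g^\circ$, and by Santal\'o's formula
\begin{equation}\label{eq:single}
\mu_1=F_*\big(a\,dx\,dv\,dw|_{\cP_g^\circ}\big),\qquad a=e^{-\int\sigma}\,k(x,v,-w)\ge c .
\end{equation}

Let $\cL_g$ be the set of $(\xi,s,\eta,t)$ with $\xi,\eta\in\overline{\Gamma_g}$, $s,t\ge0$ and $s+t\le T$, such that $\gamma_\xi([0,s])$ and $\gamma_\eta([0,t])$ lie in $M$ and have the same endpoint. This set is compact. If $g^i\to g$, every limit of points of $\cL_{g^i}$ belongs to $\cL_g$. The measure $\mu_0+\mu_1$ is supported in $\cR_g=F(\cL_g)$.

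\begin{lemma}\label{lem:sheet}
Let $p_0\in\cP_{g_0}$ be nondegenerate. There are an open interval $I\ni s_0$, a neighborhood $O$ of $F(p_0)$, a chart around the vertex and, for $g$ near $g_0$, smooth maps $b_g:O\to I$ and $H_g:O\to\R^{n-1}$, such that
\begin{equation}\label{eq:H}
\gamma_\xi(b_g(z))-\gamma_\eta(L-b_g(z))=(0,H_g(z)),\qquad z=(\xi,\eta,L)\in O .
\end{equation}
These maps depend continuously on $g$ in $C^\infty(\overline O)$, and $H_g$ is a submersion on $\overline O$. The pairs $p\in\cP_g$ with $F(p)\in O$ and $s\in I$ are nondegenerate and satisfy $s=b_g(F(p))$. They are mapped diffeomorphically by $F$ onto the \emph{sheet} $S_g=\{H_g=0\}$.
\end{lemma}

\begin{proof}
Choose the chart so that the first component of $v_0+w_0$ is positive. Let $G(z,s)=\gamma_\xi(s)-\gamma_\eta(L-s)$. Since $\partial_sG=v_0+w_0$ at the given point, the implicit function theorem solves $G^1=0$ uniquely as $s=b_g(z)$. Let $H_g$ consist of the other components of $G(z,b_g(z))$. The map $G$ is a submersion, as one sees by varying $(\xi,s)$ with $(\eta,L-s)$ fixed. Hence $H_g$ is a submersion. The inverse of $F$ on $S_g$ is $z\mapsto(\xi,b_g(z),\eta,L-b_g(z))$.
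\end{proof}

We identify $S_g$ with the corresponding set of pairs, and write $S_g^+$ for the part where the vertex lies in $M$. In general several sheets may pass through one point of $Z$. This does not happen for short pairs; compare \cite[Lemmas 2.1 and 2.2]{KLU}.

\begin{lemma}\label{lem:one}
Let $p_0$ be short and nondegenerate. After shrinking $O$ and the neighborhood of $g_0$, we have $O\subset\{L<T\}$ and $\cR_g\cap O\subset S_g$. Moreover, on $O$ the measure $\mu_0+\mu_1$ equals the measure $a\,dx\,dv\,dw$ on $S_g^+$.
\end{lemma}

\begin{proof}
We claim that every $p\in\cL_g$ with $F(p)\in O$ has $s\in I$. If this fails for arbitrarily small neighborhoods, we find in the limit a point $(\xi_0,s_0+f,\eta_0,t_0-f)\in\cL_{g_0}$ with $f\ne0$. By symmetry, assume $0<f\le t_0$. Then $\exp_{x_0}(fv_0)=\exp_{x_0}(-fw_0)$. The second geodesic is part of a short segment, so it is the only minimizing geodesic between these points. The first has the same length, so $v_0=-w_0$, a contradiction.

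The claim gives $\cR_g\cap O\subset S_g$. It also gives $\mu_0(O)=0$, because ballistic paths correspond to degenerate pairs. Finally, a pair in $S_g$ is interior exactly when its vertex is interior to $M$. If $x_0\notin\Sigma$, this follows from the lower semicontinuity of $\tau$. If $x_0\in\Sigma$, then $s_0=t_0=0$, and it follows from transversality. We conclude by \eqref{eq:single}.
\end{proof}

The next lemma compares two metrics, possibly on different manifolds with boundary $\Sigma$. Objects attached to $g_j$ carry the index $j$.

\begin{lemma}\label{lem:diff}
Let $f$ be a smooth function on an open subset of $\cP_{g_1}$ on which $\xi,\eta\in\Gamma_{g_2}$. In a chart, put
\begin{gather*}
e=\pi_2(\xi,s+f)-\pi_2(\eta,t-f),\\
v'=\dot\gamma^2_\xi(s+f),\qquad w'=\dot\gamma^2_\eta(t-f).
\end{gather*}
Assume that $g_2(v',v'+w')\ge c>0$, with $g_2$ evaluated at $\pi_2(\xi,s+f)$. Then
\[
|J^2_Y(s+f)|\le C\,|de(Y,0)|\qquad\text{for all }Y\in K_1(\xi,s).
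\]
\end{lemma}

\begin{proof}
The vector $(Y,0)$ is tangent to $\cP_{g_1}$, and
\[
de(Y,0)=J_Y^2(s+f)+df(Y,0)\,(v'+w').
\]
By \eqref{eq:first}, $g_2(J^2_Y(s+f),v')=g_1(J^1_Y(s),v)=0$. Taking the product with $v'$ gives $|df(Y,0)|\le C|de(Y,0)|$, and the result follows.
\end{proof}

\subsection{Lipschitz dependence on the metric}

\begin{proposition}\label{prop:lip}
Consider two admissible media of the form \eqref{eq:model} on $M$. Assume that they have the same $\sigma$ and $\kappa$, bounded in $C^1$, and that $g_1,g_2$ lie in a compact set of metrics. Then $W(\mu^1,\mu^2)\le C\|g_1-g_2\|_{C^1}$.
\end{proposition}

No convexity is assumed, so individual exit points may be discontinuous in $g$. The proof is given in section \ref{sec:app}.

\section{Estimates on multiple scattering}\label{sec:ms}

The estimates of this section use only that $\sigma\ge0$ and that $k$ is bounded. They apply in particular to the albedo measure $\bar\mu$ of the medium with $\sigma=0$ and $k=2A$. We write $|E|$ for the volume of a Borel set $E$.

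\begin{lemma}\label{lem:flux}
The paths that leave tangentially form a null set. For every Borel set $E\subset\Gamma_g$, we have $\mu(\{\eta\in E\})\le C|E|$.
\end{lemma}

Along a unit speed geodesic, let $\mathsf J(r)$ be the matrix of normal Jacobi fields with $\mathsf J(0)=0$ and $\mathsf J'(0)={\rm Id}$, written in a parallel orthonormal frame. The following lemma says that a geodesic spends little time near its conjugate points.

\begin{lemma}\label{lem:conj}
For all geodesics of $N$ and all $0<\rho\le1$,
\[
|\{r\in[0,T]:\ |\det\mathsf J(r)|\le\rho\}|\le C\rho^{1/(n-1)} .
\]
\end{lemma}

\begin{proposition}\label{prop:ms}
Let $\alpha=(2n^2+4n+1)^{-1}$. For every Borel set $E\subset Z$, we have $\mu_\ms(E)\le C|E|^\alpha$.
\end{proposition}

These three statements are proved in section \ref{sec:app}. Since $H_g$ is a submersion, the tube $\{z\in O:|H_g(z)|\le\rho\}$ has volume at most $C\rho$. This gives the form in which we use the proposition.

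\begin{corollary}\label{cor:tube}
Let $O$ and $H_g$ be as in Lemma \ref{lem:sheet}. If $|\phi|\le\rho$ and $\phi$ vanishes outside $\{z\in O:|H_g(z)|\le\rho\}$, then $|\la\phi,\mu_\ms\ra|\le C\rho^{1+\alpha}$. Here $\mu$ may be the albedo measure of any medium with boundary $\Sigma$ in the classes considered, with a metric unrelated to $g$.
\end{corollary}

If $\mu^1$ and $\mu^2$ have the same metric and coefficients \eqref{eq:model}, put $h=\|\sigma_1-\sigma_2\|_\infty+\|\kappa_1-\kappa_2\|_\infty$. The weights in \eqref{eq:paths} then differ by at most $Ch(m+1)A^m\le Ch(2A)^m$. Hence
\begin{equation}\label{eq:coefdiff}
|\mu^1_m-\mu^2_m|\le Ch\,\bar\mu_m,\qquad m\ge0 .
\end{equation}

\section{Proof of Theorems \ref{thm:metric}, \ref{thm:coef} and \ref{thm:sharp}}\label{sec:inv}

We first show that media with close measurements have close metrics, without a rate. We then obtain the rate near a given metric.

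\subsection{The limiting problem}

\begin{proposition}\label{prop:limit}
For $j=1,2$, let $g_j^i\to g_j$ in $C^\infty(M_j)$ as $i\to\infty$. Let $\mu^{j,i}$ be the albedo measures of admissible media with metrics $g_j^i$. If $W(\mu^{1,i},\mu^{2,i})\to0$ and $T>2\rad(M_1,g_1)$, there is an isometry $\Psi_0:(M_1,g_1)\to(M_2,g_2)$ equal to the identity on $\Sigma$.
\end{proposition}

\begin{proof}
\emph{Step 1: $F(\cP^\circ_{g_1})\subset\cR_{g_2}$.} Since $\cR_{g_2}$ is closed, it suffices to treat a nondegenerate $p_0\in\cP_{g_1}^\circ$. Suppose that $F(p_0)\notin\cR_{g_2}$. Apply Lemma \ref{lem:sheet} and shrink $O\subset\{L<T\}$ so that, for large $i$, it is disjoint from $\cR_{g_2^i}$ and the sheet $S_{g_1^i}$ consists of interior pairs. Take $\chi\in C_c^\infty(O;[0,1])$ with $\chi(F(p_0))=1$, and let
\[
\phi=\chi\,(\rho-|H_{g_1^i}|)_+,\qquad 0<\rho\le1 .
\]
These functions are uniformly Lipschitz. By \eqref{eq:single} and positivity, $\la\phi,\mu^{1,i}\ra\ge c\rho$. By Corollary \ref{cor:tube}, $\la\phi,\mu^{2,i}\ra=\la\phi,\mu_\ms^{2,i}\ra\le C\rho^{1+\alpha}$. Letting $i\to\infty$ gives $c\rho\le C\rho^{1+\alpha}$, which is false for small $\rho$.

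The same inclusion holds with the indices exchanged. Applying both inclusions to pairs $(\xi,s,\xi,s)$ with small $s$, we find $\Gamma_{g_1}=\Gamma_{g_2}=:\Gamma$.

\smallskip
\emph{Step 2: for every $p=(\xi,s,\eta,t)$ in the closure of $\cP_{g_1}^\circ$ in $\cP_{g_1}$, there are $s',t'$ such that}
\begin{equation}\label{eq:match}
\begin{gathered}
(\xi,s',\eta,t')\in\cL_{g_2},\qquad s'+t'=s+t,\\
K_2(\xi,s')=K_1(\xi,s),\qquad K_2(\eta,t')=K_1(\eta,t).
\end{gathered}
\end{equation}
The set of $p$ with this property is closed. It thus suffices to find one such $p$ in each non-empty open set $U\subset\cP_{g_1}^\circ$. By Step 1, for every $p\in U$ there is $p'\in\cL_{g_2}$ with $F(p')=F(p)$.

If $p'$ is degenerate, then $\gamma_\xi^2$ crosses $\Sigma$ transversally at time $s+t$, with outgoing label $\eta$. Let $U_0$ be the closed subset of $U$ where this happens. For fixed $(\xi,s)$, it happens for at most countably many $(\eta,t)$, because transversal crossings are isolated. On the other hand, $(\eta,t)$ takes uncountably many values as $w$ ranges over an open subset of $S_xM_1$. So $U_0$ has empty interior.

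Cover the nondegenerate pairs of $\cP_{g_2}$ by countably many compact sets $\mathcal C_m$, each contained in a sheet. Then $U$ is the union of $U_0$ and of the closed sets $U\cap F^{-1}(F(\mathcal C_m\cap\cL_{g_2}))$. By Baire's theorem, one of the latter contains a non-empty open set. On that set, $f=b_{g_2}\circ F-s$ is smooth and $(\xi,s+f,\eta,t-f)$ is a nondegenerate element of $\cL_{g_2}$. Lemma \ref{lem:diff} with $e=0$ gives $K_1(\xi,s)\subset K_2(\xi,s+f)$. The dimensions agree, so the spaces are equal. The same argument applies to the other leg. This proves \eqref{eq:match}, and the statement with the indices exchanged holds as well.

\smallskip
\emph{Step 3: if $p\in\cP_{g_1}^\circ$ is short, then $\pi_2(\xi,s)=\pi_2(\eta,t)\in M_2$.} The vectors whose $g_2$-geodesic is somewhere tangent to $\Sigma$ form the image of the $(2n-2)$-dimensional manifold $S\Sigma\times\R$, hence a null set in $SN_2$. So $\gamma_\xi^2$ is nowhere tangent to $\Sigma$ for almost every $\xi$. By continuity, we may assume that this holds for both $\xi$ and $\eta$. Then \eqref{eq:match} implies $s'\le\tau_2(\xi)$ and $t'\le\tau_2(\eta)$.

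Suppose that $s'<s$. Then $2s'<T$, and $(\xi,s',\xi,s')$ lies in the closure of $\cP^\circ_{g_2}$. We apply Step 2 to this pair, with the indices exchanged. The smaller of the two resulting lengths is a number $s''\in[0,s']$ with
\[
K_1(\xi,s'')=K_2(\xi,s')=K_1(\xi,s).
\]
A non-zero Jacobi field along $\gamma_\xi^1$ therefore vanishes at $s''$ and at $s>s''$. This is impossible on a short segment. Hence $s'\ge s$, and likewise $t'\ge t$. Since $s'+t'=s+t$, we have $s'=s$ and $t'=t$.

\smallskip
\emph{Step 4: the isometry.} By Lemma \ref{lem:short} and Step 3, the formula
\[
\Psi_0(\pi_1(\xi,s))=\pi_2(\xi,s),\qquad(\xi,s)\text{ short for }g_1,
\]
defines a map $M_1\to M_2$. It is smooth because $\pi_1$ is a submersion, and near $\Sigma$ it is the identity in boundary normal coordinates. Differentiating in $s$ shows that $\Psi_0^*g_2(v,v)=1$ for $v$ in a non-empty open subset of each $S_xM_1$. A quadratic form is determined by its values on such a set, so $\Psi_0^*g_2=g_1$. Thus $\Psi_0$ is a local diffeomorphism, and it sends interior points to interior points. By compactness and connectedness it is a covering of $M_2$. Each point of $\Sigma$ has exactly one preimage, so $\Psi_0$ is a diffeomorphism.
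\end{proof}

\subsection{The local estimate}

We write $q\lesssim\delta^{1-}$ if $q\le C_\eps\delta^{1-\eps}$ for every $\eps\in(0,1)$. By \eqref{eq:interp}, if functions bounded in $C^\infty$ satisfy such an estimate in $L^1$, they satisfy it in every $C^l$.

\begin{proposition}\label{prop:local}
Let $\cB$ be a compact set of metrics on $M$, and let $g_0\in\cB$ satisfy $T>2\rad(M,g_0)$. There is a neighborhood $\cN$ of $g_0$ in $\cB$ such that the conclusion of Theorem \ref{thm:metric} holds for all admissible media with $g_1,g_2\in\cN$ and $\delta\le1$. The diffeomorphisms $\Psi$ remain in a bounded subset of $C^\infty$.
\end{proposition}

\begin{proof}
We shrink $\cN$ finitely many times, independently of $\eps$.

\smallskip
\emph{Step 1: the distance between two sheets.} Let $p_0$ be a short nondegenerate pair for $g_0$, and take $O$ as in Lemma \ref{lem:one}. Let $\chi\in C_c^\infty(O;[0,1])$ have small support and equal $1$ near $F(p_0)$. Set
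\[
\zeta=\chi H_{g_2}\big|_{S^+_{g_1}},\qquad h=\sup|\zeta| .
\]
We use the coordinates $(x,v,w)$ on $S^+_{g_1}$, identifying the unit spheres of nearby metrics by rescaling. Then $\zeta$ is compactly supported in a fixed patch of $\R^{3n-2}$ or of a half-space, and it is bounded in $C^\infty$. Since $H_{g_1}=0$ on $S_{g_1}$, the number $h$ is as small as we wish when $\cN$ is small. Consider the test function
\[
\phi=\min\big(\chi|H_{g_2}|,\ (h-|H_{g_1}|)_+\big).
\]
Its Lipschitz constant is at most $C$, and it equals $|\zeta|$ on $S^+_{g_1}$. It vanishes on $\cR_{g_2}$ by Lemma \ref{lem:one}. That lemma and Corollary \ref{cor:tube} therefore give
\begin{equation}\label{eq:key}
c\|\zeta\|_{L^1}\le\la\phi,\mu^1\ra\le C\delta+\la\phi,\mu^2_\ms\ra\le C\delta+Ch^{1+\alpha}.
\end{equation}
Fix $\eps_0>0$ with $(1+\alpha)(1-\eps_0)>1$. By \eqref{eq:interp},
\[
h\le C\delta^{1-\eps_0}+Ch^{(1+\alpha)(1-\eps_0)} .
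\]
For small $\cN$ the last term is at most $h/2$. So $h\le C\delta^{1-\eps_0}$, and hence $h^{1+\alpha}\le C\delta$. Returning to \eqref{eq:key}, we obtain $\|\zeta\|_{L^1}\le C\delta$, and then $\|\zeta\|_{C^1}\lesssim\delta^{1-}$.

\smallskip
\emph{Step 2: separating the legs.} On the part of $S^+_{g_1}$ where $\chi=1$, put $f=b_{g_2}-b_{g_1}$. This function is uniformly small when $\cN$ is small. By \eqref{eq:H}, the function $e$ of Lemma \ref{lem:diff} equals $(0,\zeta)$. The quantity $g_2(v',v'+w')$ is close to $1+\la v_0,w_0\ra>0$. Hence, for pairs in $S^+_{g_1}$ near $p_0$,
\begin{gather}
|\pi_2(\xi,s+f)-\pi_2(\eta,t-f)|\lesssim\delta^{1-},\label{eq:near}\\
|J^2_Y(s+f)|\lesssim\delta^{1-}\qquad\text{for }Y\in K_1(\xi,s),\ |Y|=1.\label{eq:J1}
\end{gather}
The diagonal pair $(\xi_0,s_0,\xi_0,s_0)$ is also short and nondegenerate, so the same estimates hold near it. At a pair $(\xi,s,\xi,s)$ the corresponding function $f$ vanishes, since this is a pair for every metric. We obtain
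\begin{equation}\label{eq:J2}
|J^2_Y(s)|\lesssim\delta^{1-}\qquad\text{for }Y\in K_1(\xi,s),\ |Y|=1 .
\end{equation}

Fix such a $Y$ and write $J=J_Y^2$. We have $|J(s)|+|J'(s)|\ge c$ and $|J''|\le C$. If $|J(s)|\ge c/2$, then $|f|\le C|J(s)|$. Otherwise $|J'(s)|\ge c/2$. Since $f$ is small, Taylor's formula in a parallel frame then gives
\[
\tfrac c4|f|\le|J(s+f)|+|J(s)| .
\]
In both cases $|f|\lesssim\delta^{1-}$, by \eqref{eq:J1} and \eqref{eq:J2}. With \eqref{eq:near}, this yields
\begin{equation}\label{eq:meet}
\dist\big(\pi_2(\xi,s),\pi_2(\eta,t)\big)\lesssim\delta^{1-}
\end{equation}
for all $p\in\cP_{g_1}$ near $p_0$ with vertex in $M$.

\smallskip
\emph{Step 3: the diffeomorphism.} The vectors $\Phi_{g_0}(\xi,s)$ with $(\xi,s)$ short form an open subset $V$ of $SM$. It meets every fiber, by Lemma \ref{lem:short}. Choose a compact set $Q\subset V$ that is a finite union of sets $B_m\times D_m$ in local trivializations. Here $B_m$ is a closed coordinate ball or half-ball, $D_m$ is a closed spherical cap, and the relative interiors of the $B_m$ cover $M$.

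For $g\in\cN$, the inverse function theorem defines $\Phi_g^{-1}$ near $Q$, close to the short branch of $\Phi_{g_0}^{-1}$. Put
\[
\psi=\pi_2\circ\Phi_{g_1}^{-1}.
\]
This map is bounded in $C^\infty$, and it is $C^1$-close to $(x,v)\mapsto x$ for small $\cN$. Also $\psi(x,v)=x$ for $x\in\Sigma$. We claim that
\begin{equation}\label{eq:fiber}
\dist(\psi(x,v),\psi(x,w))\lesssim\delta^{1-}\qquad\text{for }(x,v),(x,w)\in Q .
\end{equation}
Near a triple $(x_0,v_0,w_0)$ with both vectors in $V$ and $v_0\ne-w_0$, this is \eqref{eq:meet}. If $v_0=-w_0$, we pass through a third vector of $V$ at $x_0$, different from $\pm v_0$. The claim follows by compactness.

Embed $N$ in a Euclidean space, and let $\Pi$ be the nearest point retraction of a tubular neighborhood. Take a partition of unity $\chi_m$ subordinate to the interiors of the $B_m$. With $v_m$ the center of $D_m$, define
\[
\Psi(x)=\Pi\Big(\sum_m\chi_m(x)\,\psi(x,v_m)\Big).
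\]
This map is bounded in $C^\infty$, is $C^1$-close to the inclusion $M\to N$, and is the identity on $\Sigma$. It is therefore a diffeomorphism of $M$ onto itself. By \eqref{eq:fiber}, $|\Psi(x)-\psi(x,v)|\lesssim\delta^{1-}$ on $Q$. By interpolation, the same holds for first derivatives.

Now apply the geodesic vector field $X$ of $g_1$. We have $X\Psi=d\Psi(v)$, while $X\psi=\dot\gamma_\xi^2(s)$ has unit length for $g_2$. Hence
\[
|(\Psi^*g_2-g_1)(v,v)|\lesssim\delta^{1-}\qquad\text{on }Q .
\]
Each fiber of $Q$ contains one of the caps $D_m$. Since all norms on the space of quadratic forms are equivalent, $\|\Psi^*g_2-g_1\|_{C^0}\lesssim\delta^{1-}$. A last interpolation gives \eqref{eq:stab}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:metric}}

By compactness, it suffices to prove the theorem for metrics in a neighborhood of a given $(g_1^0,g_2^0)\in\cB_1\times\cB_2$. If $\delta$ has a positive lower bound over all admissible media with metrics in some such neighborhood, we take $\delta_0$ below that bound, and there is nothing to prove.

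Otherwise Proposition \ref{prop:limit} provides an isometry $\Psi_0:(M_1,g_1^0)\to(M_2,g_2^0)$ that fixes $\Sigma$ pointwise. Pulling back a medium by $\Psi_0$ does not change its albedo measure. We apply Proposition \ref{prop:local} to $\cB=\cB_1\cup\Psi_0^*\cB_2$ and $g_0=g_1^0$, and compose the resulting diffeomorphism with $\Psi_0$. \qed

\subsection{Proof of Theorem \ref{thm:coef}}

Pull back the second medium by $\Psi$. Its coefficients remain bounded in $C^\infty$. By Theorem \ref{thm:metric} and Proposition \ref{prop:lip}, replacing its metric by $g_1$ changes its albedo measure by an amount $\lesssim\delta^{1-}$. It therefore suffices to prove the estimate when $M_1=M_2=M$ and $g_1=g_2=g$. By compactness we may assume that $g$ is close to a fixed $g_0$, and we take $Q$ as above. Let
\[
h=\|\sigma_1-\sigma_2\|_\infty+\|\kappa_1-\kappa_2\|_\infty .
\]
For $(x,v)=\Phi_g(\xi,s)$, write $\mathcal I\sigma(x,v)=\int_0^s\sigma(\gamma_\xi(r))\,dr$. The densities in \eqref{eq:single} are
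\[
a_j(x,v,w)=\kappa_j(x)\,\Theta(-\la v,w\ra)\,e^{-\mathcal I\sigma_j(x,v)-\mathcal I\sigma_j(x,w)} .
\]
Let $D$ be the maximum of $|a_1-a_2|(x,v,v)$ over $Q$, and fix a small $\eps>0$.

We first bound $h$ in terms of $D$. On $Q$, the function
\[
q=\log\frac{a_1}{a_2}(x,v,v)=\log\frac{\kappa_1}{\kappa_2}-2\,\mathcal I(\sigma_1-\sigma_2)
\]
satisfies $|q|\le CD$. Hence $|Xq|\le CD^{1-\eps}$ by \eqref{eq:interp}. But
\[
Xq=\Big\la\nabla\log\frac{\kappa_1}{\kappa_2},v\Big\ra-2(\sigma_1-\sigma_2)(x),
\]
and the functions $1,v^1,\dots,v^n$ are linearly independent on a spherical cap. Thus $\|\sigma_1-\sigma_2\|_\infty\le CD^{1-\eps}$. The formula for $q$ then gives
\begin{equation}\label{eq:hD}
h\le CD^{1-\eps}.
\end{equation}

It remains to estimate $D$, which we may assume positive. Cover the data of the diagonal pairs $(x,v,v)$, $(x,v)\in Q$, by finitely many sets $O$ from Lemma \ref{lem:one}. The maximum $D$ is attained at a point $z_*\in S_g^+$ that lies at distance at least $c$ from the boundary of one of them. On $S_g^+$ we have $|a_1-a_2|\le Ch$. By \eqref{eq:interp} and \eqref{eq:hD}, the Lipschitz constant of $a_1-a_2$ near $z_*$ is therefore at most $CD^{1-2\eps}$. So $a_1-a_2$ has constant sign and modulus at least $D/2$ within distance $r=cD^{2\eps}$ of $z_*$.

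For $0<\rho\le r$, consider
\[
\phi=(\rho-|H_g|)_+\big(1-\dist(z,z_*)/r\big)_+ ,
\]
whose Lipschitz constant is at most $C$. By Lemma \ref{lem:one}, the ballistic and single scattering terms contribute at least $c\rho Dr^{3n-2}$ in modulus to $\la\phi,\mu^1-\mu^2\ra$. By \eqref{eq:coefdiff} and Corollary \ref{cor:tube}, multiple scattering contributes at most $Ch\rho^{1+\alpha}$. Hence
\[
c\rho D^{1+(6n-4)\eps}\le C\delta+CD^{1-\eps}\rho^{1+\alpha}.
\]
Take $\rho=c'D^{(6n-3)\eps/\alpha}$, with $c'$ small. Then $\rho\le r$, and the last term is absorbed by the left-hand side. We obtain $D^{1+C_n\eps}\le C\delta$, where $C_n$ depends only on $n$. Since $\eps$ is arbitrary, \eqref{eq:hD} gives $h\lesssim\delta^{1-}$. Interpolation completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}

Estimate \eqref{eq:fwd} follows from Proposition \ref{prop:lip}, \eqref{eq:coefdiff} and Lemma \ref{lem:flux}.

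For the second statement, let $g_1$ be the Euclidean metric on the unit ball. Let $T>2$, and take the same constant $\sigma$ and $\kappa$ in both media. Choose a smooth function $\chi$ with compact support in the open ball, with $\nabla\chi(0)=0$ and $\Delta\chi(0)\ne0$. For small $h>0$, set
\[
g_2=e^{2a\chi(x/h)}g_1,\qquad a=e^{-1/h}.
\]
These metrics tend to $g_1$ in $C^\infty$ as $h\to0$, and $\delta\le Ca/h$ by \eqref{eq:fwd}. The scalar curvature of $g_2$ at the origin has modulus at least $ca/h^2$. An estimate $\|\Psi^*g_2-g_1\|_{C^2}\le C\delta$ would bound it by $Ca/h$, which is impossible for small $h$. \qed

\section{Proof of Lemmas \ref{lem:flux} and \ref{lem:conj} and Propositions \ref{prop:ms} and \ref{prop:lip}}\label{sec:app}

We denote by $\omega$ the volume of $\mathbb S^{n-1}$.

\begin{proof}[Proof of Lemma \ref{lem:flux}]
We saw in Step 3 of the proof of Proposition \ref{prop:limit} that the vectors whose geodesic is somewhere tangent to $\Sigma$ form a null set. This settles the first assertion for $m=0$. The second holds for $m=0$ because the ballistic map $\xi\mapsto\eta$ is injective and preserves volume.

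For $m\ge1$, fix the $m-1$ flight times between consecutive collisions. By Santal\'o's formula, $d\xi\,dt_1$ induces on $(x_1,v_1^-)$ a measure bounded by $dx\,dv$. Integration over a new direction multiplies this bound by $\omega$, and a free flight of fixed duration preserves it. After integration over the flight times, the measure induced by \eqref{eq:paths} on $(x_m,v_m)$ is thus at most
\[
(\omega\|k\|_\infty)^m\frac{T^{m-1}}{(m-1)!}\,dx\,dv .
\]
So tangential exits are negligible. The vectors that leave within time $T$ with $\eta\in E$ have volume at most $T|E|$. Summing over $m$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conj}]
Fix $r_0$. The Wronskian identity $\mathsf J'^{\,T}\mathsf J=\mathsf J^T\mathsf J'$ shows that $\mathsf J'(r_0)$ maps $\ker\mathsf J(r_0)$ into the orthogonal complement of the range of $\mathsf J(r_0)$. It does so injectively, by uniqueness for the Jacobi equation. In a basis adapted to the kernel, divide the columns of $\mathsf J(r)$ that vanish at $r_0$ by $r-r_0$. The resulting matrix has an invertible limit. So $\det\mathsf J$ vanishes at $r_0$ to order exactly $\dim\ker\mathsf J(r_0)\le n-1$.

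By compactness, $\max_{0\le j\le n-1}|\partial_r^j\det\mathsf J|\ge c$ uniformly, and all derivatives are bounded. We can therefore divide $[0,T]$ into a bounded number of intervals, on each of which one of these derivatives has modulus at least $c/2$. If that derivative has order $0$, the interval does not contribute for small $\rho$. Otherwise we use the classical sublevel set estimate \cite{CCW}: if $j\ge1$ and $|f^{(j)}|\ge1$ on an interval, then $|\{|f|\le\rho\}|\le C_j\rho^{1/j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ms}]
The total mass is bounded, so we may assume $|E|\le1$. We drop the attenuation and bound $k$ by a constant. For $m\ge2$, fix $\xi$ and the first $m-2$ collisions. Let $\gamma$ be the geodesic followed afterwards, parametrized by the time elapsed since entry. The next collision occurs at a time $s$ and produces a direction $v$. After a flight of duration $r$, the last collision takes place at the space-time point
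\[
G(s,v,r)=\big(s+r,\ \exp_{\gamma(s)}(rv)\big)\in\R\times N .
\]
Using a parallel frame along $\gamma$, we view $G$ as a map on $[0,T]\times\mathbb S^{n-1}\times[0,T]$. It is bounded in $C^2$.

Let $v_r$ be the direction at the end of the flight. Then $\partial_rG=(1,v_r)$. The derivatives in $v$ are $(0,\mathsf J(r)\,\cdot)$, and their spatial parts are orthogonal to $v_r$. Finally, $\partial_sG=(1,J)$ with $\la J,v_r\ra=\la\dot\gamma(s),v\ra$, by the first variation formula. Hence
\[
|\det dG|=|\det\mathsf J(r)|\,\big(1-\la\dot\gamma(s),v\ra\big).
\]
Let $0<\rho\le1$. By Lemma \ref{lem:conj}, the set where one of the two factors is at most $\rho$ has measure at most
\[
C\rho^{1/(n-1)}+C\rho^{(n-1)/2}\le C\rho^{1/n}.
\]
On its complement, $|\det dG|\ge\rho^2$ and $\|dG^{-1}\|\le C\rho^{-2}$. By Taylor's formula, two distinct points of the complement at distance less than $c\rho^2$ have distinct images. So $G$ is at most $C\rho^{-2(n+1)}$-to-one there. The image under $G$ of the measure $ds\,dv\,dr$ on this set has density at most $C\rho^{-2n-4}$.

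Let $E_\xi=\{(\eta,L):(\xi,\eta,L)\in E\}$. By Santal\'o's formula, the points of $\R\times SM$ from which a particle leaves within time $T$ with $(\eta,L)\in E_\xi$ have volume at most $T|E_\xi|$. The last two collisions therefore contribute at most
\[
C\big(\rho^{-2n-4}|E_\xi|+\rho^{1/n}\big).
\]
Integration over the first $m-2$ collisions gives a factor $(\omega T\|k\|_\infty)^{m-2}/(m-2)!$. Summing over $m$ and integrating in $\xi$, we find
\[
\mu_\ms(E)\le C\big(\rho^{-2n-4}|E|+\rho^{1/n}\big).
\]
We take $\rho=|E|^{n\alpha}$, or let $\rho\to0$ if $|E|=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lip}]
Let $h=\|g_1-g_2\|_{C^1}$, which we may assume small. We represent the albedo measure by a random path in the orthonormal frame bundle of $N$. The frame is parallel transported along the geodesic directed by its first vector. At the times of a Poisson process of rate $\omega$, it is multiplied on the right by independent Haar distributed elements of $O(n)$. Let $L$ be the first return time to $\Sigma$, and $m$ the number of collisions before $L$. For a test function $\phi$ as in the definition of $W$,
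\begin{equation}\label{eq:prob}
\la\phi,\mu\ra=\int_{\Gamma_g}\mathbb E\Big[e^{\omega L-\int_0^L\sigma}\prod_{i=1}^mk(x_i,v_i^-,v_i)\ \phi(\xi,\eta,L)\Big]\,d\xi .
\end{equation}

We couple the paths of the two media. The fiberwise isometry $(g_2^{-1}g_1)^{1/2}$ identifies the two frame bundles and commutes with $O(n)$. Under this identification, the generators of the two flows differ by $O(h)$. The analogous isometry of $T^*\Sigma$ maps $\Gamma_{g_1}$ onto $\Gamma_{g_2}$, with Jacobian $1+O(h)$. This Jacobian causes an error $O(h)$ in \eqref{eq:prob}. The initial vectors matched in this way differ by $O(h)$, and we choose the initial frames $O(h)$ apart.

Use the same Poisson times and the same rotations for both paths. Their scattering angles then coincide. For an $O(n)$-invariant metric on the frame bundle, collisions act by isometries. By Gronwall's lemma, the paths thus remain within $Ch$ of each other up to time $T+1$, whatever the number of collisions.

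Both integrands in \eqref{eq:prob} vanish if $\min(L_1,L_2)\ge T$. By symmetry, it suffices to treat the event $\{L_1\le L_2,\ L_1<T\}$. Let $m$ and $\eta$ refer to the first path, and let $\theta=(1-|\eta|^2)^{1/2}$ be the normal component of its exit direction. Put $r=C_1h/\theta$. Suppose that $\theta\ge C_2\sqrt h$ and that no collision occurs in $(L_1,L_1+r]$. Let $\lambda$ be a smooth defining function of $\Sigma$, positive inside $M$. At time $L_1+r$, its value on the second path is at most
\[
Ch-(c\theta-Ch)\,r+Cr^2 .
\]
This is negative, and $r\le1$, if $C_1$ and then $C_2$ are chosen large. So $L_2\le L_1+r$, and the two exit data differ by $O(r)$. Since $\phi$, $\sigma$ and $\kappa$ are Lipschitz, the integrands differ by at most $C(m+1)A^mr$.

In the remaining cases we bound each integrand by $CA^{m+m'}$, where $m'$ is the number of collisions in $(L_1,T]$. Given the past up to the stopping time $L_1$, these collisions form a Poisson process. The conditional expectation of $A^{m'}$ is thus at most $C$. Its contribution on the event that a collision occurs within a time $r\le1$ is at most $Cr$.

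Comparing with \eqref{eq:prob} for $\bar\mu$ and using Lemma \ref{lem:flux}, we bound the total difference by
\[
C\int\Big(\frac h\theta+\mathbf 1_{\theta<C_2\sqrt h}\Big)\,d\bar\mu
\le C\int_{\Gamma_{g_1}}\Big(\frac h{\sqrt{1-|\eta|^2}}+\mathbf 1_{1-|\eta|^2<C_2^2h}\Big)\,d\eta\le Ch .
\]
This proves the proposition.
\end{proof}

\end{document}
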